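\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\MTW}{\mathfrak{S}}
\newcommand{\Hor}{\mathcal{H}}
\newcommand{\bq}{/\!\!/}

\begin{document}
\title[Homogeneous spaces with the strong MTW condition]{Homogeneous spaces and biquotients\\ with the strong Ma--Trudinger--Wang condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Ma--Trudinger--Wang (MTW) tensor of a Riemannian manifold is the curvature which governs the regularity of optimal transport. We classify the closed simply connected manifolds carrying a homogeneous metric with the strong MTW condition. They are the compact rank one symmetric spaces, the three Wallach flag manifolds, the two Berger spaces and the Aloff--Wallach spaces. More generally, we prove that a biquotient of a compact Lie group with a bi-invariant metric satisfies the strong MTW condition, uniformly up to the cut locus, if and only if its sectional curvature is positive. This gives infinitely many homotopy types of strong MTW manifolds in dimensions $7$ and $13$. We also prove that a Berger sphere has non-negative cross-curvature exactly when the round metric is scaled along the Hopf circles by a factor at most $9/8$.
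\smallskip

\textbf{Mathematics Subject Classification (2020)}: 49Q22, 53C20, 53C30.

\textbf{Key words}: Berger sphere, biquotient, cross-curvature, homogeneous space, Ma--Trudinger--Wang condition, positive curvature
\end{abstract}

\maketitle

\section{Introduction}

A closed Riemannian manifold satisfies the {\it strong MTW condition} if a certain fourth order derivative of its squared distance, the {\it MTW tensor} $\MTW$, is uniformly positive on orthogonal pairs of vectors (see Definition \ref{def-MTW}). The condition was found by X.-N. Ma, N. Trudinger and X.-J. Wang in 2005 \cite{MTW} in their work on the regularity of optimal transport. G. Loeper \cite{Lo1} showed that its weak form is necessary for the continuity of optimal maps, and that $\MTW$ reduces to the sectional curvature on the diagonal. So a strong MTW manifold is positively curved. The converse is false, even for surfaces \cite{Ki}.

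The condition involves all minimizing geodesics, and it has been verified in few cases. It holds on round spheres \cite{Lo2}, on their small perturbations \cite{FR,FRV}, on Riemannian quotients of these, such as $\mathbb{C}P^n$ and $\mathbb{H}P^n$ \cite{KM}, and on every positively curved locally symmetric space \cite{DR}. As far as we know, the universal cover of each previously known closed example is diffeomorphic to a compact rank one symmetric space. This leaves the following two questions.

\begin{question}\label{question-1}
Must a closed simply connected manifold with the strong MTW condition be diffeomorphic to a compact rank one symmetric space?
\end{question}

\begin{question}\label{question-2}
Which closed simply connected manifolds admit a homogeneous metric with the strong MTW condition?
\end{question}

The next theorem settles both of them.

\begin{theorem}\label{main-thm}
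A closed simply connected manifold $M$ with $\dim M>1$ admits a homogeneous Riemannian metric with the strong MTW condition if and only if it is diffeomorphic to one of the following:
\begin{enumerate}
\item a compact rank one symmetric space;
\item a Berger space $SO(5)/SO(3)$ or $SU(5)/Sp(2)S^1$;
\item a Wallach space $SU(3)/T^2$, $Sp(3)/Sp(1)^3$ or $F_4/Spin(8)$;
\item an Aloff--Wallach space $SU(3)/\{\mathrm{diag}(z^p,z^q,z^{-p-q}):|z|=1\}$, with $p$ and $q$ positive and coprime.
\end{enumerate}
\end{theorem}

The necessity follows from the classification of positively curved homogeneous spaces. The new part is the existence, which comes from a converse of Loeper's theorem for biquotients. In this paper a biquotient always carries the metric induced by a bi-invariant metric (see Section \ref{sec-biquotient}).

\begin{theorem}\label{thm-biquotient}
Let $M$ be a biquotient with $\dim M>1$. Then the following statements are equivalent:
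\begin{enumerate}
\item $M$ has positive sectional curvature;
\item $M$ satisfies the strong MTW condition;
\item there is $\kappa>0$ such that, for all $x\in M$, all $v$ in the injectivity domain at $x$ and all $\xi,\eta\in T_xM$,
\begin{equation}\label{eq-main}
\MTW_{x,v}(\xi,\eta)\geq\kappa\left(|\xi\wedge\eta|^2+|v\wedge\eta|^2|\xi|^2+|v\wedge\xi|^2|\eta|^2\right).
\end{equation}
\end{enumerate}
\end{theorem}

On any manifold $\MTW_{x,v}(\xi,\eta)$ vanishes when $v$, $\xi$ and $\eta$ are collinear, and (\ref{eq-main}) says that it has no other zeros with $\xi,\eta\neq0$. Estimates of this form were introduced by Ph. Delano\"e and Y. Ge \cite{DG}. Ph. Delano\"e and F. Rouvi\`ere \cite{DR} proved one for rank one symmetric spaces, using their explicit Jacobi fields.

Two other earlier results are close to Theorem \ref{thm-biquotient}. N. Lebedeva, A. Petrunin and V. Zolotov \cite{LPZ} obtained the non-strict inequality $\MTW\geq0$ for biquotients, by viewing them as quotients of a Hilbert space. Y.-H. Kim and R. McCann \cite{KM} showed that the strong MTW condition passes from the total space of a Riemannian submersion to the base. We use their comparison of the two distance functions. But their theorem does not give the strong condition here, because a compact Lie group of rank at least two has flat planes. Moreover, the lift of $\xi$ which occurs in the comparison is not horizontal, so the curvature of $M$ at $x$ does not control it. We overcome this by showing that a non-collinear zero of $\MTW$ produces a horizontal flat through {\it another} point of the group.

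Theorem \ref{main-thm} classifies manifolds. We do not classify all their homogeneous MTW metrics. The following sharp result shows that, for general homogeneous metrics, the sign of $\MTW$ is not decided by that of the sectional curvature. Let $g_t$, $t>0$, be the Berger metric on $S^{2n+1}$, $n\geq1$, obtained by multiplying the unit round metric by $t$ along the Hopf circles. Its sectional curvature is non-negative exactly when $t\leq4/3$.

\begin{theorem}\label{thm-Berger}
The Berger sphere $(S^{2n+1},g_t)$ has non-negative cross-curvature if and only if $t\leq9/8$.
\end{theorem}

Section 2 fixes the notation and lists the known results that we need. Section 3 develops two techniques for the MTW tensor of a biquotient. Theorems \ref{main-thm} and \ref{thm-biquotient} are proved in Section 4, and Theorem \ref{thm-Berger} in Section 5.

\section{Preliminaries}

\subsection{The MTW tensor}

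Let $M$ be a closed connected Riemannian manifold. The {\it injectivity domain} $I(x)\subset T_xM$ consists of all $v$ such that $\exp_x(tv)$ is minimizing on some interval $[0,T]$ with $T>1$. It is star-shaped and contains no conjugate vector, and the union of all $I(x)$ is open in $TM$. For $v\in I(x)$, the function $f=\frac12d(\cdot,\exp_xv)^2$ is smooth near $x$, with gradient $-v$ at $x$. We put
\[
A_x(v)(\xi)=\Hess_xf(\xi,\xi),\qquad
\MTW_{x,v}(\xi,\eta)=-\frac32\,\frac{d^2}{ds^2}\Big|_{s=0}A_x(v+s\eta)(\xi).
\]
Adding to $A_x(v)(\xi)$ a term linear in $v$ does not change $\MTW$. In particular, the Hessian may be computed in any fixed chart.

\begin{definition}\label{def-MTW}
We say that $M$ satisfies the strong MTW condition if there is $\kappa>0$ such that $\MTW_{x,v}(\xi,\eta)\geq\kappa|\xi|^2|\eta|^2$ for all $x\in M$, $v\in I(x)$ and $\xi\perp\eta$. The weak MTW condition is the same inequality with $\kappa=0$. We say that $M$ has non-negative cross-curvature if $\MTW_{x,v}(\xi,\eta)\geq0$ for all $x$, $v\in I(x)$ and all $\xi,\eta$, orthogonal or not.
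\end{definition}

Loeper's identity \cite{Lo1} reads
\begin{equation}\label{eq-Loeper}
\MTW_{x,0}(\xi,\eta)=\langle R(\xi,\eta)\eta,\xi\rangle .
\end{equation}

\subsection{The index form of a bi-invariant metric}

Let $L$ be a compact connected Lie group with a bi-invariant metric. We identify all its tangent spaces with the Lie algebra $\mathfrak{l}$ by left translations. A vector field along the geodesic $g\exp tv$, $0\leq t\leq1$, is then a map $\zeta:[0,1]\to\mathfrak{l}$. Its covariant derivative is $\zeta'+\frac12[v,\zeta]$, and $\langle R(\zeta,v)v,\zeta\rangle=\frac14|[v,\zeta]|^2$. So the index form is
\[
\mathcal{I}_v(\zeta)=\int_0^1\left(|\zeta'|^2+\langle[v,\zeta],\zeta'\rangle\right)dt ,
\]
which is an affine function of $v$, and the Jacobi equation is $\zeta''+[v,\zeta']=0$.

Suppose that $v$ lies in the injectivity domain of $L$. Then $\|\ad v\|<2\pi$, since there is no conjugate point on $[0,1]$. By the index lemma,
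\begin{equation}\label{eq-index}
A^L_g(v)(\zeta(0))\leq\mathcal{I}_v(\zeta)\qquad\mbox{if }\zeta(1)=0,
\end{equation}
with equality for Jacobi fields. By Wirtinger's inequality $\pi\|\chi\|_{L^2}\leq\|\chi'\|_{L^2}$,
\begin{equation}\label{eq-Wirtinger}
\mathcal{I}_v(\chi)\leq3\int_0^1|\chi'|^2dt\qquad\mbox{if }\chi(0)=\chi(1)=0 .
\end{equation}

\subsection{Biquotients}\label{sec-biquotient}

Let $U$ be a closed subgroup of $L\times L$, with Lie algebra $\mathfrak{u}$, acting on $L$ by $(u_1,u_2)\cdot g=u_1gu_2^{-1}$. Assume that the action is free modulo its ineffective kernel. The {\it biquotient} $M=L\bq U$ is the orbit space, with the metric for which the projection $\varpi:L\to M$ is a Riemannian submersion. The vertical space at $g$ is $\{\Ad(g^{-1})a-b:(a,b)\in\mathfrak{u}\}$, so the horizontal space is
\[
\Hor_g=\{w\in\mathfrak{l}:\langle\Ad(g)w,a\rangle=\langle w,b\rangle\mbox{ for all }(a,b)\in\mathfrak{u}\}.
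\]
This description shows that
\begin{equation}\label{eq-slide}
w\in\Hor_g\ \mbox{ and }\ [z,w]=0\quad\Longrightarrow\quad w\in\Hor_{g\exp z}.
\end{equation}
The following consequence is well known (see \cite{Ta,Wi}).

\begin{lemma}\label{lemma-flat}
If $M=L\bq U$ has positive sectional curvature, then any two commuting vectors in the same space $\Hor_g$ are linearly dependent.
\end{lemma}

\begin{proof}
Otherwise they span an Abelian plane $\mathfrak{a}$. By (\ref{eq-slide}), the flat totally geodesic immersed surface $g\exp\mathfrak{a}$ is horizontal. So $\varpi$ immerses it isometrically in $M$ and maps its geodesics to geodesics. This gives a plane of zero curvature in $M$.
\end{proof}

\subsection{Positively curved examples}\label{sec-examples}

By \cite{AW,BB,Be,Wa}, a closed simply connected homogeneous manifold of positive sectional curvature and dimension bigger than one is diffeomorphic to a space listed in Theorem \ref{main-thm}. A complete proof is in \cite{WZ}. We also need the form of the standard positively curved metrics, for which we refer to \cite{Zi}.

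The spaces in (1) and (2) of Theorem \ref{main-thm} have normal homogeneous metrics of positive curvature \cite{Be}. These are biquotients.

Each space $G/H$ in (3) and (4) has an intermediate subgroup $H\subset K\subset G$. It is $U(2)$ in $SU(3)$, $Sp(2)Sp(1)$ in $Sp(3)$, and $Spin(9)$ in $F_4$. For a bi-invariant metric $Q$ on $G$ and $0<t<1$, the left invariant metric $Q_t=tQ|_{\mathfrak{k}}+Q|_{\mathfrak{k}^\perp}$ induces a positively curved homogeneous metric on $G/H$ \cite{AW,Wa}. The positively curved Eschenburg spaces \cite{Es} and Bazaikin spaces \cite{Ba} are also Riemannian quotients of $(G,Q_t)$, by two-sided actions of closed subgroups $U\subset G\times K$. For them, $(G,K)$ is $(SU(3),U(2))$ and $(SU(5),U(4))$ respectively.

All these spaces are biquotients in our sense, by Cheeger's construction. Give $L=G\times K$ the bi-invariant metric $Q\oplus\frac{t}{1-t}Q|_{\mathfrak{k}}$. Then the multiplication $L\to(G,Q_t)$ is a Riemannian submersion. So the quotient of $(G,Q_t)$ by $U\subset G\times K$ is isometric to the quotient of $L$ by the two-sided action
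\[
(g,k')\mapsto(u_1gk^{-1},kk'u_2^{-1}),\qquad(u_1,u_2)\in U,\ k\in K.
\]

\section{Two techniques for the MTW tensor of a biquotient}

Throughout this section $M=L\bq U$ is a biquotient. For $v,\eta,w\in\mathfrak{l}$, we define
\[
Z(t)=\int_0^te^{\theta\ad v}w\,d\theta,\qquad \overline{Z}=\int_0^1Z(t)\,dt,\qquad
\Psi(v,\eta,w)=\int_0^1\big|[\eta,Z(t)-\overline{Z}]\big|^2dt .
\]
Notice that $\Psi(v,\eta,w)=0$ if and only if $[\eta,e^{t\ad v}w]=0$ for all $t\in[0,1]$, and then by analyticity for all $t\in\mathbb{R}$.

\subsection{A lower bound from the submersion}

Fix $g\in L$, put $x=\varpi(g)$, and identify $T_xM$ with $\Hor_g$.

\begin{lemma}\label{lemma-submersion}
For any $v\in I(x)$ and $\xi\in T_xM$, there is $w\in\Hor_{g\exp v}$ such that $\xi$ is the orthogonal projection of $-Z(1)$ to $\Hor_g$, and
\[
\MTW_{x,v}(\xi,\eta)\geq\Psi(v,\eta,w)\qquad\mbox{for all }\eta\in T_xM .
\]
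In particular, $M$ has non-negative cross-curvature.
\end{lemma}

\begin{proof}
Put $\tilde y=g\exp v$, $y=\varpi(\tilde y)$, $f=\frac12d_M(\cdot,y)^2$ and $\tilde f=\frac12d_L(\cdot,\tilde y)^2$. Horizontal lifts of minimizing geodesics are minimizing, so $v$ lies in the injectivity domain of $L$. The function $\tilde f-f\circ\varpi$ is thus smooth near $g$. It is non-negative and vanishes at $g$.

Let $B=\nabla d\varpi$ be the second fundamental form of the map $\varpi$ at $g$. It does not depend on $v$. For any $\tilde\xi\in\mathfrak{l}$ with $d\varpi(\tilde\xi)=\xi$, the chain rule gives
\[
\Hess_g(f\circ\varpi)(\tilde\xi,\tilde\xi)=A_x(v)(\xi)-\langle v,B(\tilde\xi,\tilde\xi)\rangle .
\]
Together with (\ref{eq-index}), this yields
\begin{equation}\label{eq-barrier}
A_x(v)(\xi)\leq\mathcal{I}_v(\zeta)+\langle v,B(\zeta(0),\zeta(0))\rangle
\end{equation}
for every $v\in I(x)$ and every smooth $\zeta$ with $d\varpi(\zeta(0))=\xi$ and $\zeta(1)=0$.

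We first find a field which gives equality. For $w\in\Hor_{\tilde y}$, consider the geodesics
\[
\gamma_\epsilon(t)=\tilde y\exp\big((t-1)(v+\epsilon w)\big),\qquad 0\leq t\leq1.
\]
They are horizontal, because $v\in\Hor_{\tilde y}$ by (\ref{eq-slide}). Their variation field is the Jacobi field with $\zeta(1)=0$ and $\zeta'(1)=w$, i.e., $\zeta(t)=-Z(1-t)$. The point $x$ is not in the cut locus of $y$. So we can choose $w$ with $d\varpi(\zeta(0))=\xi$, and $\varpi\circ\gamma_\epsilon$ is minimizing for small $\epsilon$. Then $\tilde f-f\circ\varpi$ vanishes along the curve $\epsilon\mapsto\gamma_\epsilon(0)$, so its Hessian vanishes on $\zeta(0)$. Hence (\ref{eq-barrier}) is an equality for this $\zeta$.

Now let $\chi$ be a smooth field with $\chi(0)=\chi(1)=0$. Apply (\ref{eq-barrier}) to $v+s\eta$ and $\zeta+s\chi$, for small $s$ of either sign. Since equality holds at $s=0$, we may compare the coefficients of $s^2$. Writing $F=[\eta,\zeta]$ and integrating by parts, we get
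\begin{align*}
-\tfrac13\MTW_{x,v}(\xi,\eta)&\leq\mathcal{I}_v(\chi)+\int_0^1\big(\langle[\eta,\zeta],\chi'\rangle+\langle[\eta,\chi],\zeta'\rangle\big)dt\\
&=\mathcal{I}_v(\chi)+2\int_0^1\langle F,\chi'\rangle dt .
\end{align*}
Let $\overline F$ be the mean value of $F$, so that $\int_0^1|F-\overline F|^2dt=\Psi(v,\eta,w)$. Choose $\chi$ with $\chi'=-\frac13(F-\overline F)$, which is compatible with the boundary conditions. By (\ref{eq-Wirtinger}), the right side is at most $\frac13\Psi-\frac23\Psi=-\frac13\Psi$. This proves the lemma.
\end{proof}

\subsection{Moving along a totally geodesic subgroup}

In Lemma \ref{lemma-submersion}, the vectors $\eta$ and $w$ are horizontal at different points, so Lemma \ref{lemma-flat} does not apply to them directly. When $\Psi$ vanishes, we can find a third point at which both are horizontal.

\begin{lemma}\label{lemma-zero}
Assume that $M$ has positive sectional curvature. Let $v,\eta\in\Hor_g$ and $w\in\Hor_{g\exp v}$, with $\eta\neq0$ and $w\neq0$. If $\Psi(v,\eta,w)=0$, then $v$ and $w$ are multiples of $\eta$.
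\end{lemma}

\begin{proof}
Let $\mathfrak{s}\subset\mathfrak{l}$ be the subalgebra generated by all $e^{t\ad v}w$, $t\in\mathbb{R}$. Then $w\in\mathfrak{s}$, $[v,\mathfrak{s}]\subset\mathfrak{s}$ and $[\eta,\mathfrak{s}]=0$. Write $v=v_1+v_2$ with $v_1\in\mathfrak{s}$ and $v_2\in\mathfrak{s}^\perp$. The space $[v_2,\mathfrak{s}]$ lies in $\mathfrak{s}$ because $v_2=v-v_1$. It also lies in $\mathfrak{s}^\perp$ because the metric is bi-invariant. So $[v_2,\mathfrak{s}]=0$. In particular $[v_1,v_2]=0$, and we may put
\[
g'=g\exp v_1=g\exp v\exp(-v_2).
\]
By (\ref{eq-slide}), $[v_1,\eta]=0$ implies $\eta\in\Hor_{g'}$, and $[v_2,w]=0$ implies $w\in\Hor_{g'}$. Since $[\eta,w]=0$, Lemma \ref{lemma-flat} at $g'$ shows that $w$ is a nonzero multiple of $\eta$.

Differentiating $[\eta,e^{t\ad v}\eta]=0$ at $t=0$, we get $(\ad\eta)^2v=0$. Hence $[\eta,v]=0$, because $\ad\eta$ is skew-symmetric. Lemma \ref{lemma-flat} at $g$ then gives $v\in\mathbb{R}\eta$.
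\end{proof}

\section{Proofs of Theorem \ref{main-thm} and Theorem \ref{thm-biquotient}}

\subsection{A uniform estimate}

The tensor $\MTW$ may be singular at the cut locus, but $\Psi$ is smooth everywhere. This allows a compactness argument.

\begin{lemma}\label{lemma-uniform}
Let $M=L\bq U$ have positive sectional curvature. Then there is $\delta>0$ such that
\[
\Psi(v,\eta,w)\geq\delta\left(|v\wedge\eta|^2|w|^2+|w\wedge\eta|^2\right)
\]
for all $g\in L$, all $v,\eta\in\Hor_g$ with $|v|\leq\operatorname{diam}M$, and all $w\in\Hor_{g\exp v}$.
\end{lemma}

\begin{proof}
Both sides are quadratic in $\eta$ and in $w$. So if the lemma fails, there is a sequence $(g_i,v_i,\eta_i,w_i)$ as in the statement, with $|\eta_i|=|w_i|=1$, of the form
\[
v_i=\mu_i\eta_i+\epsilon_ia_i,\qquad w_i=\lambda_i\eta_i+\epsilon_ib_i,
\]
where $a_i,b_i\perp\eta_i$, $|a_i|^2+|b_i|^2=1$, $\lambda_i\geq0$, $\epsilon_i>0$ and
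\begin{equation}\label{eq-small}
\epsilon_i^{-2}\Psi(v_i,\eta_i,w_i)\to0 .
\end{equation}
All these quantities are bounded. We pass to a subsequence along which they converge, and denote the limits by dropping the index. Then $\Psi(v,\eta,w)=0$. By Lemma \ref{lemma-zero}, $\epsilon_i\to0$, $\lambda_i\to1$ and $v=\mu\eta$. We shall prove $a=b=0$, which contradicts $|a|^2+|b|^2=1$.

{\bf Claim 1:} $[\eta,b]=0$ and $a=0$.

Since $[v_i,\eta_i]=\epsilon_i[a_i,\eta_i]$, we have
\[
e^{t\ad v_i}w_i=\lambda_i\eta_i+\epsilon_i\Big(e^{t\ad v_i}b_i+\lambda_i\int_0^te^{\theta\ad v_i}[a_i,\eta_i]\,d\theta\Big).
\]
So $\epsilon_i^{-1}[\eta_i,e^{t\ad v_i}w_i]$ converges uniformly on $[0,1]$ to
\[
E(t)=\Big[\eta,\ e^{t\ad v}b+\int_0^te^{\theta\ad v}[a,\eta]\,d\theta\Big].
\]
By (\ref{eq-small}), the primitive of $E$ is constant, i.e., $E\equiv0$. From $E(0)=0$ we get $[\eta,b]=0$, and hence $[v,b]=0$. From $E'(0)=0$ we then get $[\eta,[a,\eta]]=0$, so $[a,\eta]=0$. The vector $a$ lies in $\Hor_g$ and is orthogonal to $\eta$. So $a=0$ by Lemma \ref{lemma-flat}.

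{\bf Claim 2:} $b=0$.

By (\ref{eq-slide}), $\eta_i$ is horizontal at $g_i\exp(\mu_i\eta_i)$. By Claim 1, this point has distance $o(\epsilon_i)$ from $g_i\exp v_i$. The horizontal distribution is smooth and $L$ is compact, so $\eta_i$ has distance $o(\epsilon_i)$ from $\Hor_{g_i\exp v_i}$. This space contains $w_i$. Hence the limit $b$ of $b_i=(w_i-\lambda_i\eta_i)/\epsilon_i$ lies in $\Hor_{g\exp v}$, as does $\eta$. These two vectors are orthogonal and commute. So $b=0$ by Lemma \ref{lemma-flat}.
\end{proof}

\subsection{The two theorems and a corollary}

\begin{proof}[Proof of Theorem \ref{thm-biquotient}]
Clearly (3) implies (2), and (2) implies (1) by (\ref{eq-Loeper}).

Assume (1). Let $v\in I(x)$ and $\xi,\eta\in T_xM$, where we may suppose $|\eta|=1$. Choose $w$ by Lemma \ref{lemma-submersion}. By Lemma \ref{lemma-uniform},
\begin{equation}\label{eq-w}
\MTW_{x,v}(\xi,\eta)\geq\delta\left(|v\wedge\eta|^2|w|^2+|w\wedge\eta|^2\right).
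\end{equation}

Since $\xi$ is the projection of $-Z(1)$ to $\Hor_g$, we have $|\xi|\leq|w|$. Choose $C>0$ with $|[a,b]|\leq C|a\wedge b|$ for all $a,b\in\mathfrak{l}$. Then $|e^{t\ad v}\eta-\eta|\leq C|v\wedge\eta|$ for $0\leq t\leq1$. Decomposing $w$ along $\eta$ and $\eta^\perp$, we see that $e^{t\ad v}w$, and hence $Z(1)$, has distance at most $|w\wedge\eta|+C|v\wedge\eta||w|$ from the line $\mathbb{R}\eta$. This line lies in $\Hor_g$, so
\[
|\xi\wedge\eta|\leq|w\wedge\eta|+C|v\wedge\eta||w| .
\]
Decomposing $v$ in the same way gives
\[
|v\wedge\xi|\leq(\operatorname{diam}M)\,|\xi\wedge\eta|+|v\wedge\eta||\xi| .
\]
Thus each of the three terms in (\ref{eq-main}) is at most a fixed multiple of the right side of (\ref{eq-w}). This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
A homogeneous metric with the strong MTW condition is positively curved by (\ref{eq-Loeper}). So $M$ belongs to the list, by the classification quoted in Section \ref{sec-examples}. Conversely, we saw there that each space in the list has a positively curved homogeneous metric which makes it a biquotient. By Theorem \ref{thm-biquotient}, this metric satisfies the strong MTW condition.
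\end{proof}

The same argument applies to the inhomogeneous spaces in Section \ref{sec-examples}. The Aloff--Wallach spaces and the positively curved Bazaikin spaces each realize infinitely many homotopy types \cite{AW,Ba}. Some positively curved Eschenburg spaces are not homotopy equivalent to any closed homogeneous Riemannian manifold \cite{Es}. So we obtain the following.

\begin{corollary}
The standard positively curved metrics on the Eschenburg and Bazaikin spaces satisfy the strong MTW condition. In each of the dimensions $7$ and $13$, there are infinitely many homotopy types of closed simply connected strong MTW manifolds. In dimension $7$, some of these homotopy types contain no closed homogeneous Riemannian manifold.
\end{corollary}

\section{Berger spheres and the proof of Theorem \ref{thm-Berger}}

For $t\leq1$, the metric $g_t$ is the round metric or its Cheeger deformation along the Hopf action. So it is a biquotient, and Lemma \ref{lemma-submersion} applies. From now on we assume $t>1$ and put
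\[
\nu=\frac1{t-1}.
\]
The inequality $t\leq9/8$ then means $\nu\geq8$.

\subsection{Reduction to the round sphere}

In this section $\langle\cdot,\cdot\rangle$, $\nabla$, $\exp$ and $c_1=\frac12d^2$ refer to the unit round metric. Let $X$ be the unit Hopf field, $\phi_\lambda$ its flow, and $\omega(\xi,\eta)=\langle\nabla_\xi X,\eta\rangle$. The form $\omega$ has kernel $\mathbb{R}X$ and restricts to the K\"ahler form of $X^\perp$, so
\begin{equation}\label{eq-omega}
|\omega(\xi,\eta)|\leq|\xi\wedge\eta\wedge X| .
\end{equation}
For $p\in T_xS^{2n+1}$ with $r=|p|\in(0,\pi)$, the Hessian of $c_1(\cdot,\exp_xp)$ at $x$ is
\begin{equation}\label{eq-H}
H_p(\z,\z)=(1-u)|\z|^2+\frac{u}{\rho}\langle p,\z\rangle^2,\qquad u=1-r\cot r,\quad\rho=r^2 .
\end{equation}

We describe a velocity $v$ of $g_t$ by its momentum $p=v+(t-1)\langle v,X\rangle X$, which is linear in $v$. The Hamiltonian of $g_t$ is $\frac12\big(|p|^2-\frac{1}{1+\nu}\langle p,X\rangle^2\big)$, and its two terms Poisson commute. So the $g_t$-geodesic with momentum $p$ at $x$ ends at
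\[
y=\phi_{\lambda_0}(\exp_xp),\qquad\lambda_0=-\langle p,X\rangle/(1+\nu).
\]
The sphere $|p|=\pi$ is mapped into a circle and thus consists of conjugate vectors. Hence $r<\pi$ on the injectivity domain of $g_t$.

Fix a nonzero $p$ in this domain, and consider the function
\[
(x',\lambda)\mapsto c_1(\phi_\lambda x',y)-\tfrac12(1+\nu)\lambda^2
\]
near $(x,\lambda_0)$. Its second derivative in $\lambda$ at that point is $-W$, where
\[
W=1+\nu-H_p(X,X)\geq\nu>0.
\]
Write $\phi_{-\lambda}y=\exp_{x'}p'$. The function is critical in $\lambda$ exactly when $\lambda=-\langle p',X\rangle/(1+\nu)$. The critical value is then the energy of the $g_t$-geodesic from $x'$ to $y$ with momentum $p'$. So for $x'$ near $x$, the local maximum in $\lambda$ equals $\frac12d_{g_t}(x',y)^2$.

Up to terms of third order in $(\xi,\lambda)$, we have $\phi_\lambda(\exp_x\xi)=\exp_x(\xi+\lambda X+\lambda\nabla_\xi X)$. Therefore, up to a term linear in $p$, the form $A_x(v)(\xi)$ of $g_t$ equals
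\[
\max_{\lambda\in\mathbb{R}}\left(H_p(\xi+\lambda X,\xi+\lambda X)-2\lambda\,\omega(\xi,p)-(1+\nu)\lambda^2\right).
\]
Let $z=\xi+\lambda X$ for the maximizing $\lambda$. Then $(1+\nu)\lambda=H_p(z,X)-\omega(z,p)$, so $\xi\mapsto z$ is a linear isomorphism. Differentiating the maximum twice along $p+s\eta$, we find that the corresponding value of the MTW tensor is
\begin{equation}\label{eq-Berger}
\MTW=3\left(Q-\ell^2/W\right),
\end{equation}
where
\[
Q=-\tfrac12(\partial_\eta^2H)_p(z,z),\qquad \ell=(\partial_\eta H)_p(z,X)-\omega(z,\eta).
\]

Choose an oriented three-dimensional space $V$ containing $p$, $\eta$ and $z$, and a positive orthonormal basis $e_1,e_2,e_3$ of it in which
\[
p=(r,0,0),\qquad\eta=(\eta_1,\eta_2,0),\qquad z=(z_1,z_2,z_3).
\]
Put
\[
y_1=\eta_2z_1,\quad y_2=\eta_1z_2,\quad y_3=\eta_1z_3,\qquad \sigma=\rho+u^2,\quad\tau=\sigma-2u .
\]
As a function of $r$, $u$ satisfies $ru'=\tau+u$ and $\rho u''=2u(1+\tau)$. Using these identities to differentiate (\ref{eq-H}), we get
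\begin{equation}\label{eq-Q}
\begin{split}
\rho\,Q={}&\tfrac12\eta_2^2\left((\tau-u)z_2^2+(\tau+u)z_3^2\right)\\
&+uy_1^2+u(1+\tau)(y_2^2+y_3^2)-2\tau y_1y_2 .
\end{split}
\end{equation}
We also get $(\partial_\eta H)_p(z,\cdot)=\langle N,\cdot\rangle$ for a vector $N\in V$. With the cross product $D=z\times\eta$ in $V$, it satisfies
\begin{equation}\label{eq-N}
r(N+D)=\begin{pmatrix}\eta_2(uz_2-rz_3)\\ uy_1-(\tau+u)y_2+ry_3\\ r(y_1-y_2)-(\tau+u)y_3\end{pmatrix}.
\end{equation}

\subsection{Two inequalities in one variable}

\begin{lemma}\label{lemma-trig}
For $0<r<\pi$, we have $3u>\rho$, $\tau>u$, and
\begin{gather}
\frac{2u^2}{\tau-u}+\frac{2\rho}{\tau+u}\leq8,\label{eq-trig-1}\\
(\sigma-8\tau)^2+\rho\tau^2\leq(1+\tau)(8u-\rho)^2 .\label{eq-trig-2}
\end{gather}
The left side of (\ref{eq-trig-1}) tends to $8$ as $r\to0$.
\end{lemma}

\begin{proof}
Let $j_k$ be the spherical Bessel functions, which are positive on $(0,\pi)$ for $k\geq0$, and put $\alpha_k=rj_{k+1}(r)/j_k(r)$. Then $\alpha_0=u$, $\alpha_k\to0$ as $k\to\infty$, and the three-term recurrence \cite{Wat} reads
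\[
\alpha_k=\frac{\rho}{2k+3-\alpha_{k+1}} .
\]
Since $\rho<10$, descending induction gives $\alpha_k<2$ for $k\geq2$. Write $\alpha=\alpha_1$ and $\beta=\alpha_2$. Then
\begin{equation}\label{eq-cf}
\rho=u(3-\alpha)=\alpha(5-\beta),\qquad \rho/7<\beta<\rho/5<\alpha<3 .
\end{equation}
We also have $\alpha<2\beta$. This is clear if $\beta>3/2$, and otherwise $\alpha\leq2\rho/7<2\beta$.

By (\ref{eq-cf}), $3u>\rho$, $\tau=u(1+u-\alpha)$, $\sigma=u(3+u-\alpha)$, and
\[
\frac\alpha u=\frac{3-\alpha}{5-\beta}\leq\frac35 .
\]
Hence $\tau-u\geq\frac25u^2$ and $\tau+u\geq2u>\frac23\rho$. So the two terms in (\ref{eq-trig-1}) are at most $5$ and $3$. They tend to these values as $r\to0$, because $u$, $\alpha$ and $\beta$ tend to $0$.

The right side of (\ref{eq-trig-2}) minus its left side factors as $(8+u)(8\mathcal{A}-\mathcal{B})$, where
\[
\mathcal{A}=(1+\tau)u^2-\tau^2,\qquad\mathcal{B}=u(\sigma+\rho)+\rho\tau(u-2).
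\]
Substituting the above expressions for $\rho$, $\tau$ and $\sigma$, and then using $u(3-\alpha)=\alpha(5-\beta)$, we find
\begin{align*}
8\mathcal{A}-\mathcal{B}&=u^2\left(-(3-\alpha)u^2+(10\alpha-6-\alpha^2)u+\alpha(10-6\alpha)\right)\\
&=\frac{u^3}{5-\beta}\left(\alpha^2+3(2\beta-\alpha)+\alpha\beta(\alpha-\beta)\right).
\end{align*}
This is positive since $\beta<\alpha<2\beta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-Berger}}

First assume $\nu\geq8$. By (\ref{eq-Berger}) and continuity at $p=0$, it suffices to prove $\ell^2\leq QW$ for $0<r<\pi$ and all $z$ and $\eta$. Only $W$ depends on $\nu$, and it increases with $\nu$, so we may take $\nu=8$.

Define a norm on $V$ by $\|a\|^2=a_1^2/8+(a_2^2+a_3^2)/(8+u)$. We claim that
\begin{equation}\label{eq-3d}
\|N\pm D\|^2\leq Q .
\end{equation}
Reversing the orientation of $V$ changes the sign of $D$ only, so it is enough to treat $N+D$. By (\ref{eq-trig-1}) and the Cauchy--Schwarz inequality,
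\[
\tfrac18(uz_2-rz_3)^2\leq\tfrac12\left((\tau-u)z_2^2+(\tau+u)z_3^2\right).
\]
So the first line of (\ref{eq-Q}) dominates the contribution of the first entry of (\ref{eq-N}). Now multiply the second line of (\ref{eq-Q}) by $8+u$, and subtract the squares of the other two entries of (\ref{eq-N}). Since $(\tau+u)^2+\rho=\sigma(1+\tau)$, the result is
\[
(8u-\rho)\left(y_1^2+(1+\tau)(y_2^2+y_3^2)\right)+2(\sigma-8\tau)y_1y_2+2r\tau y_1y_3 .
\]
This is non-negative by (\ref{eq-trig-2}) and $8u>\rho$, which proves (\ref{eq-3d}).

Write $X=X_V+X_0$, with $X_V=(X_1,X_2,X_3)\in V$ and $X_0\perp V$. Then
\begin{gather*}
W=8X_1^2+(8+u)(X_2^2+X_3^2+|X_0|^2),\\
|z\wedge\eta\wedge X|^2=\langle D,X_V\rangle^2+|D|^2|X_0|^2 .
\end{gather*}
By (\ref{eq-omega}), there are real numbers $c$ and $c'$ with $c^2+c'^2\leq1$ such that
\[
\ell=\langle N+cD,X_V\rangle+c'|D||X_0| .
\]
The Cauchy--Schwarz inequality gives
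\[
\frac{\ell^2}{W}\leq\|N+cD\|^2+\frac{(1-c^2)|D|^2}{8+u} .
\]
The right side is convex in $c$, because $\|D\|^2\geq|D|^2/(8+u)$. So it is bounded by the larger of its values at $c=\pm1$, and hence by $Q$. Thus $g_t$ has non-negative cross-curvature.

Now assume $\nu<8$. By Lemma \ref{lemma-trig}, we can choose $r$ so small that $p=rX$ lies in the injectivity domain and the left side of (\ref{eq-trig-1}) exceeds $\nu$. Take $e_1=X$, and choose orthonormal $e_2,e_3\in X^\perp$ with $\omega(e_2,e_3)=-1$. For $\eta=e_2$ and $z=z_2e_2+z_3e_3$, we have $W=\nu$ and $\ell=\langle N+D,e_1\rangle$. So (\ref{eq-Berger})--(\ref{eq-N}) give
\[
\frac\rho3\,\MTW=\frac12\left((\tau-u)z_2^2+(\tau+u)z_3^2\right)-\frac{(uz_2-rz_3)^2}{\nu}.
\]
This is negative for $z_2=u/(\tau-u)$ and $z_3=-r/(\tau+u)$, which completes the proof of Theorem \ref{thm-Berger}.\qed

\medskip

We have not decided whether $g_t$ satisfies the weak MTW condition for $9/8<t\leq4/3$. After taking a product, the answer is complete.

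\begin{corollary}
The product of $(S^{2n+1},g_t)$ with a round $S^2$ satisfies the weak MTW condition if and only if $t\leq9/8$. In particular, for $9/8<t\leq4/3$ it is a simply connected homogeneous manifold with non-negative sectional curvature which violates the weak MTW condition.
\end{corollary}

\begin{proof}
We use the product argument of \cite{KM}. The MTW tensor of a product is the sum of those of its factors, and $S^2$ has non-negative cross-curvature by Lemma \ref{lemma-submersion}. This proves the condition for $t\leq9/8$. For $t>9/8$, choose $(v,\xi,\eta)$ on the Berger sphere with $\MTW<0$. On $S^2$, take the zero velocity and collinear vectors $\xi',\eta'$ with $\langle\xi',\eta'\rangle=-g_t(\xi,\eta)$. Then $(\xi,\xi')$ and $(\eta,\eta')$ are orthogonal, and the MTW tensor of the product is negative on this pair.
\end{proof}

\end{document}
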